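\documentclass[a4paper,12pt]{article}

\usepackage[top=3.0cm,bottom=3.0cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{}[theorem]
\numberwithin{equation}{section}

\newcommand{\del}{\backslash}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\st}{st}

\begin{document}

\title{The Class of Quasi-graphic Matroids Has Finitely Many Excluded Minors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Quasi-graphic matroids are a common generalisation of frame matroids and lifted-graphic matroids. We prove the conjecture of Chen and Geelen that the class of quasi-graphic matroids has only finitely many excluded minors. We also disprove two further conjectures of theirs, by showing that the class of frame matroids and the class of lifted-graphic matroids each have excluded minors of arbitrarily large branch-width.
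\end{abstract}

\section{Introduction}

A graph $G$ is a {\em framework} for a matroid $N$ when the following four conditions hold.
\begin{itemize}
\item[(QG1)] The edges of $G$ are the elements of $N$.
\item[(QG2)] The rank of the edge set of a component of $G$ is at most its number of vertices.
\item[(QG3)] For every vertex $v$, no non-loop edge at $v$ belongs to $\cl_N(E(G-v))$.
\item[(QG4)] No circuit of $N$ forms a subgraph of $G$ with more than two components.
\end{itemize}
Geelen, Gerards, and Whittle \cite{GGW} called the matroids with a framework {\em quasi-graphic}. They showed that these matroids form a minor-closed class, which includes all frame matroids and all lifted-graphic matroids. Chen and Geelen \cite{CG} found infinitely many excluded minors for each of these two subclasses. Their examples are all quasi-graphic, and they predicted that the larger class behaves better.

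\begin{conjecture}(\cite{CG}, Conjecture 1.5.)\label{conj}
The class of quasi-graphic matroids has finitely many excluded minors, up to isomorphism.
\end{conjecture}

The closest earlier results settle two special cases. Funk and Mayhew \cite{FM} proved that there are finitely many excluded minors of each fixed rank. Chen \cite{Chen} proved that the only $9$-connected excluded minors are $U_{3,7}$ and $U_{4,7}$, and identified low connectivity, where a matroid may have exponentially many frameworks, as the main obstacle. The corresponding finiteness theorem for bicircular matroids is due to DeVos, Funk, Goddyn, and Royle \cite{DFGR}. We prove Conjecture \ref{conj} in full.

\begin{theorem}\label{main}
Up to isomorphism, only finitely many matroids are excluded minors for the class of quasi-graphic matroids.
\end{theorem}

The proof shows that there are finitely many excluded minors of each branch-width, and that their branch-width is bounded. This division is familiar from Thomassen's proof of the excluded-minor theorem for surfaces \cite{Th} and from work on Rota's Conjecture. In the first part we apply Tutte's linking theorem along nested separations, as in \cite{GW,BG}. No finite field is available to bound the number of ways in which the two sides of a separation interact, so we use monotone local connectivities instead. This part uses compactness, and we obtain no explicit bound on the size of an excluded minor. The second part develops the idea behind the fixed vertices of \cite{Chen}: a non-graphic restriction lying far from a vertex forces that vertex to appear in every framework.

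Chen and Geelen also conjectured that the excluded minors for lifted-graphic matroids, and those for frame matroids, have bounded branch-width (\cite{CG}, Conjectures 1.3 and 1.4). Both statements are false.

\begin{theorem}\label{second}
The class of frame matroids and the class of lifted-graphic matroids each have excluded minors of arbitrarily large branch-width.
\end{theorem}

For this we use the tightening and relaxing construction of \cite{CW,CG}. What is new is that it can be carried out on a toroidal grid.

Section 2 collects facts about frameworks. Section 3 treats bounded branch-width. In Section 4 we find a non-graphic restriction that avoids a large wall. Theorems \ref{main} and \ref{second} are proved in Sections 5 and 6.

\section{Preliminaries}

Our matroid terminology is that of Oxley \cite{Oxley}. We write $\sqcap_N(X,Y)=r_N(X)+r_N(Y)-r_N(X\cup Y)$, and call $X$ and $Y$ {\em skew} when this number is zero. We write
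\[\lambda_N(X)=\sqcap_N(X,E(N)-X)=r_N(X)+r^*_N(X)-|X|.\]
A {\em cocycle} is a union of cocircuits, or equivalently the complement of a flat. We abbreviate $X\cup\{e\}$ to $X+e$. Until Section 6, {\em excluded minor} means excluded minor for the class of quasi-graphic matroids.

We use three facts about a connected matroid $N$ (\cite{Oxley}, Section 4.3). For each element $e$, one of $N\del e$ and $N/e$ is connected. This choice can be made so as to keep a given connected minor not containing $e$. If $N$ is simple and non-empty, then $N/e$ is connected for some $e$. By Tutte's theorem (\cite{Oxley}, Theorem 10.3.1), a minor-minimal non-graphic matroid is connected, has at most ten elements, and has corank at most five. Hence a minimal non-graphic restriction of any matroid is connected and has corank at most five.

In a graph $G$, a {\em link} is a non-loop edge. The {\em star} $\st_G(v)$ is the set of edges at $v$, and $\st_G(U)$ is the union of the stars of the vertices in $U$. For $X\subseteq E(G)$, the subgraph formed by $X$ is $G[X]$, and its vertex set is $V_G(X)$. We often identify a subgraph with its edge set. Subgraphs are {\em disjoint} if they share no vertex. A graph is {\em $2$-connected} if it is connected and loopless, has an edge, and has no cut vertex. A {\em block} is a loop or a maximal $2$-connected subgraph.

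Condition (QG3) at $v$ says that each link at $v$ lies in a cocircuit contained in $\st(v)$. Equivalently, $v$ has degree one in no circuit. The second assertion of (1) below goes back to Seymour \cite{Sey}.

\begin{theorem}(\cite{GGW}, Theorem 2.7 and Lemmas 3.7 and 4.1.)\label{ggw}
\begin{enumerate}
\item Let $G$ be a connected graph satisfying {\rm(QG1)} and {\rm(QG3)} for $N$. If $|V(G)|\geq r(N)$, then $G$ is a framework for $N$. If $|V(G)|>r(N)$, then $N=M(G)$.
\item Let $G$ be a framework for $N$. Then $G\del e$ is a framework for $N\del e$, and $G/e$ is a framework for $N/e$ if $e$ is a link. If $e$ is a loop at $v$ but not a loop of $N$, then a framework for $N/e$ is obtained by removing $v$ and $e$, turning each link $vw$ into a loop at $w$, and placing the other loops at $v$, which are loops of $N/e$, arbitrarily.
\end{enumerate}
\end{theorem}

A cycle of a framework is {\em balanced} if it is a circuit, and a subgraph is {\em balanced} if all its cycles are. The balanced cycles have the {\em theta property}: no theta subgraph contains exactly two of them.

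\begin{theorem}(\cite{BFS}, Theorem 1.2 of the corrected version.)\label{bfs}
Let $G$ be a framework for $N$, where $G$ or $N$ is connected. Then the unbalanced cycles of $G$ can be divided into two classes $\cL$ and $\cF$ as follows. Each cycle in $\cL$ meets each cycle in $\cF$, and a set is dependent exactly when it contains a balanced cycle, two cycles in $\cL$, or a connected subgraph with two cycles.
\end{theorem}

We always fix such a division. If $G[X]$ has $c(X)$ components, of which $b(X)$ are balanced, then
\begin{equation}\label{rank}
r_N(X)=\begin{cases}|V(X)|-c(X)+1&\text{if $G[X]$ contains a cycle in $\cL$,}\\ |V(X)|-b(X)&\text{otherwise.}\end{cases}
\end{equation}
If no two cycles in $\cL$ are disjoint, we may take $\cL=\emptyset$, and $G$ is a {\em frame representation}. If no two cycles in $\cF$ are disjoint, we may take $\cF=\emptyset$, and $G$ is a {\em lifted-graphic representation}; then so is every graph with the same cycle matroid. The following facts are direct consequences of Theorem \ref{bfs} and (\ref{rank}).

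\begin{itemize}
\item[(F1)] Disjoint subgraphs $X,Y$ satisfy $\sqcap(X,Y)\leq1$. A balanced subgraph that meets the rest of $G$ in at most one vertex is a separator of $N$.
\item[(F2)] If $N$ is connected and $G$ has $c\geq2$ components and no isolated vertex, then $\cF=\emptyset$ and $|V(G)|=r(N)+c-1$. Hence a connected quasi-graphic matroid has a connected framework, and each of its frameworks with exactly $r(N)$ vertices is connected.
\item[(F3)] For $Z\subseteq E(G)$, let $G\circ Z$ be obtained from $G-V(Z)$ by adding each link $vw$ with $v\notin V(Z)$ and $w\in V(Z)$ as an unbalanced loop at $v$. Suppose that every component of $G[Z]$ is unbalanced, as happens when every component of $N|Z$ is non-graphic. If $G[Z]$ contains a cycle in $\cL$, then $N/Z=M(G/Z)$. Otherwise $G\circ Z$ is a frame representation of $N/Z$, apart from some loops of $N/Z$. The latter conclusion also holds when $G$ is balanced and $G[Z]$ is connected.
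\item[(F4)] Let $G[Y]$ be connected, and unbalanced unless $G$ is balanced. A path outside $Y$ that meets $V(Y)$ exactly in its two ends lies in a circuit meeting $Y$. In a frame representation, so does an unbalanced cycle outside $Y$ with at most one vertex in $V(Y)$, together with a minimal path from it to $V(Y)$.
\end{itemize}

A {\em system} in $N$ is a family $(K_v:v\in V)$ of cocycles such that each element belongs to at most two of them. Its {\em graph} has vertex set $V$. An element in both $K_u$ and $K_v$ is a link $uv$. An element in $K_v$ alone is a loop at $v$, which we call a {\em half-edge}. The other elements are loops placed arbitrarily. This graph satisfies (QG1) and (QG3).

Let $S\subseteq V$, and suppose that each component of the subgraph induced by $S$ has a half-edge or a link leaving $S$. Using rooted spanning trees, we can order $S$ so that each $K_v$ has an element in no earlier cocycle. Therefore
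\begin{equation}\label{drop}
r\Big(E(N)-\bigcup_{v\in S}K_v\Big)\leq r(N)-|S|.
\end{equation}

We call $Z\subseteq E(M)$ a {\em lifting set} of $M$ if $\lambda_M(Z)\leq1$ and $M/Z$ is graphic.

\begin{lemma}\label{basic}
Let $M$ be an excluded minor.
\begin{enumerate}
\item No system of $r(M)$ cocycles in $M$ has a connected graph.
\item $M$ is connected and simple, and $M/e$ is non-graphic for every $e$.
\item $M$ does not have two disjoint lifting sets.
\item Let $H$ be a component of the graph of a system $(K_v)$ of $r(M)$ cocycles in $M$. If every other component has a half-edge, then $Z=\bigcup_{v\notin V(H)}K_v$ is a lifting set.
\end{enumerate}
\end{lemma}
\begin{proof}
Theorem \ref{ggw} gives (1). Direct sums and parallel extensions of quasi-graphic matroids are quasi-graphic, so $M$ is connected and simple. A connected graph for $M/e$ would give a system contradicting (1). This proves (2).

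Suppose that $Z_1$ and $Z_2$ are disjoint lifting sets. Both are non-empty, so $\lambda(Z_1)=1$. The matroid $M/(E(M)-Z_1)$ is a minor of $M/Z_2$, so it is graphic. Connected graphs for it and for $M/Z_1$ have $r(M)+1$ vertices in total. Identifying a vertex of one with a vertex of the other contradicts (1). This proves (3).

In (4), the set $Z$ is non-empty by (1), and we may assume that $Z\neq E(M)$. Apply (\ref{drop}) to the vertices outside $H$, and then to all but one vertex of $H$. This gives $r(E(M)-Z)\leq|V(H)|$ and $r(Z)\leq r(M)-|V(H)|+1$. Since $M$ is connected, both are equalities and $\lambda(Z)=1$. So $(K_v:v\in V(H))$ is a system of $r(M/Z)+1$ cocycles in $M/Z$ with a connected graph, and $M/Z$ is graphic by Theorem \ref{ggw}.
\end{proof}

We call a framework {\em strong} if it has no isolated vertex and the star of every vertex incident with a link is a cocircuit. The next lemma adapts an argument given in \cite{GGW} for $3$-connected matroids.

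\begin{lemma}\label{strong}
Every connected non-graphic quasi-graphic matroid $N$ has a strong framework.
\end{lemma}
\begin{proof}
Choose a connected framework $G$ with as many loops as possible. It has $r(N)$ vertices. Suppose that $G$ has more than one block. Its end-blocks are unbalanced by (F1). If $\cL$ and $\cF$ each contained two disjoint cycles, then these four cycles would lie in one block, and an unbalanced cycle in another block would miss a cycle of each class. So $G$ is a frame or a lifted-graphic representation. In the latter case every block is unbalanced, and the disjoint union of the blocks is a strong framework by (\ref{rank}).

We may thus assume that $G$ is a frame representation or is $2$-connected. Then every star is a cocycle. Suppose that $\st(v)$ is not a cocircuit. We choose a cocircuit $K\subset\st(v)$ as follows.
\begin{itemize}
\item If there is a loop at $v$, let $K$ contain it. Then $K$ contains all loops at $v$.
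\item If $G$ has loops, but none at $v$, let $K$ contain the first edge of a path from $v$ to a loop.
\item If $G$ is loopless, note that $G-v$ has a balanced component $U$ by (\ref{rank}). By (F1), two edges $g,g'$ from $v$ to $U$ lie on an unbalanced cycle. Then $g'\notin\cl(E(G-v)+g)$, and we let $K$ contain $g'$ but not $g$.
\end{itemize}
In the system of stars of $G$, replace $\st(v)$ by $K$. Every component of the new graph has a half-edge. By (\ref{drop}), the rank of each component is at most its number of vertices. Since $N$ is connected, there is only one component. So the new graph is a connected framework with more loops than $G$, a contradiction.
\end{proof}

\section{Excluded minors with bounded branch-width}

We first show that a separation of small order can be displayed by few vertices.

\begin{lemma}\label{boundary}
For every $k$ there is an integer $t$ with the following property. If $N$ is a connected quasi-graphic matroid and $(A,B)$ is a partition of $E(N)$ into non-empty sets with $\lambda(A)\leq k$, then $N$ has a framework with $r(N)$ vertices in which $|V(A)\cap V(B)|\leq t$.
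\end{lemma}
\begin{proof}
There is a connected framework $G$ with $r(N)$ vertices, since we may identify two vertices of a balanced one. Choose $G$ to be a lifted-graphic representation, with $\cF=\emptyset$, if possible. Subject to this, minimise $|V(A)\cap V(B)|$.

Call the components of $G[A]$ and of $G[B]$ {\em pieces}. Let $I$ be the connected graph whose nodes are the pieces, in which each vertex of $V(A)\cap V(B)$ is an edge joining the two pieces that contain it. A piece is {\em heavy} if it contains a cycle in $\cF$. If there are $h$ heavy pieces, then (\ref{rank}) gives $|E(I)|-|V(I)|+h\leq k$. So $h$ and the cyclomatic number of $I$ are at most $k+1$. It therefore suffices to show that $I$ has at most two non-heavy leaves, and has no path $P_1P_2P_3P_4$ of non-heavy nodes of degree two.

Suppose that $G$ is a lifted-graphic representation. If a leaf is not the only piece on its side of $(A,B)$, we can detach it and attach it at a vertex of another piece on that side. If the path exists, we can perform a Whitney flip on $P_2\cup P_3$. Each operation decreases $|V(A)\cap V(B)|$, so neither is possible.

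Otherwise $\cF$ contains two disjoint cycles. A non-heavy leaf would contain a cycle in $\cL$ by (F1), and then every cycle in $\cF$ would use its vertex of attachment. So there is no such leaf. Suppose that the path exists. If $P_2$ or $P_3$ contained a cycle in $\cL$, then every cycle in $\cF$ would run through the common vertex of $P_2$ and $P_3$. So $P_2\cup P_3$ is balanced. A circuit that meets this subgraph is a cycle in it, or meets it in a path between its two vertices of attachment. Hence flipping $P_2\cup P_3$ preserves (QG3), contrary to the choice of $G$.
\end{proof}

\begin{theorem}\label{narrow}
For every $w$, there are only finitely many excluded minors with branch-width at most $w$.
\end{theorem}
\begin{proof}
Suppose that $M_1,M_2,\ldots$ are such excluded minors, with sizes tending to infinity. Some edge of an optimal branch-decomposition of $M_n$ displays two sets that each have at least a third of the elements. By Lemma \ref{basic} (3), one of them contains no lifting set. By repeatedly passing to a larger branch, we obtain a chain of displayed subsets of this set, ending in a singleton, each at least half as large as the previous one. Name the elements of the set $1,2,\ldots$ so that these subsets are initial segments.

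Passing to a subsequence, we may assume that, for every finite $X\subseteq\mathbb N$, the numbers $r_{M_n}(X)$ and $r^*_{M_n}(X)$ are eventually constant. Denote the limits by $r(X)$ and $r^*(X)$, and put $\lambda(X)=r(X)+r^*(X)-|X|$. Then $\lambda(X)\geq1$ for non-empty $X$, and infinitely many initial segments have $\lambda\leq w$. Let $k$ be the least integer for which there is an infinite strictly increasing chain $A_1\subset A_2\subset\cdots$ of non-empty finite sets with $\lambda(A_p)\leq k$.

A {\em split} of a set $A$ is a partition $(U,W)$ of $A$ into non-empty sets with $r(U)+r(W)=r(A)$ and $r^*(U)+r^*(W)=r^*(A)$.

\begin{claim}\label{chain}
We may assume that $\lambda(X)\geq k$ whenever $A_1\subseteq X\subseteq A_q$ for some $q$, and that no $A_q$ has a split.
\end{claim}
\begin{proof}[Subproof.]
The first assertion holds after discarding finitely many terms, since otherwise there would be a chain with $\lambda<k$. If $(U,W)$ is a split of $A_q$, then $\lambda(U)+\lambda(W)=k$, so both terms are less than $k$. Hence neither part contains $A_1$, and the split restricts to a split of $A_p$ for every $p\leq q$. If every $A_q$ had a split, then K\"onig's lemma would give a consistent sequence of splits, and one of its two sides would give a chain with $\lambda<k$. So only finitely many $A_q$ have splits.
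\end{proof}

By Tutte's linking theorem (\cite{Oxley}, Section 8.5), applied in $M_n$ for a large $n$, there is a partition $(C_p,D_p)$ of $A_{p+1}-A_p$, with $C_p$ independent and $D_p$ coindependent, such that $A_p$ has connectivity $k$ in $M_n/C_p\del D_p$. That is,
\[\big(r(A_p\cup C_p)-|C_p|\big)+\big(r^*(A_p\cup D_p)-|D_p|\big)-|A_p|=k.\]
For $p\leq q$, put $C=C_{p,q}=\bigcup_{p\leq j<q}C_j$ and $D=D_{p,q}=\bigcup_{p\leq j<q}D_j$. Since $\lambda(A_j)=k$ for all $j$, we obtain
\begin{equation}\label{link}
r(A_q)=r(A_p\cup C)=r(A_p)+|C|,\qquad r^*(A_q)=r^*(A_p\cup D)=r^*(A_p)+|D|.
\end{equation}

Say that a matroid $N$ {\em fits} $A_q$ if it is connected, $A_q\subsetneq E(N)$, and $r_N$ and $r^*_N$ equal $r$ and $r^*$ on the subsets of $A_q$. For such $N$, put $N[p,q]=N/C\del D$ and $B=E(N)-A_q$. By (\ref{link}), the set $C$ is independent and is skew to $A_p$ and to $B$, and the same holds for $D$ in the dual. So $N[p,q]$ has rank $r(N)-|C|$. Moreover, its rank and corank functions agree with those of $N$ on the subsets of $A_p$, and also on the subsets of $B$. Since $A_p$ has no split, a $1$-separation of $N[p,q]$ would have a side inside $B$, and that side would be a separator of $N$. Hence $N[p,q]$ fits $A_p$.

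A {\em pattern} on $A_q$ is a graph $\Lambda$ with edge set $A_q$ and at most $t$ distinguished vertices, called {\em terminals}, which has a realisation. Here $t$ is given by Lemma \ref{boundary}. A {\em realisation} is a framework $G\supseteq\Lambda$ with $r(N)$ vertices for a matroid $N$ that fits $A_q$, such that no edge outside $A_q$ is incident with a non-terminal vertex of $\Lambda$. By (F2), $G$ is connected, so every component of $\Lambda$ contains a terminal. Up to renaming vertices, there are finitely many patterns on $A_q$. Condition (QG3) at a non-terminal vertex of $\Lambda$ depends only on $r^*$, so it holds for every matroid that fits $A_q$.

Delete $D$ from a realisation, and then contract $C$ as in Theorem \ref{ggw} (2). Each contraction removes one vertex. No loop is placed arbitrarily, since $C$ is independent and $N[p,q]$ is loopless. The effect is as follows. Each component of the graph $(V(\Lambda),C)$ that is a tree shrinks to a vertex. Each other component disappears, and the remaining edges incident with it become loops at their other ends. Declare a shrunken tree to be a terminal if it contained one. We obtain a realisation, for $N[p,q]$, of a pattern on $A_p$. This pattern depends only on $\Lambda$, and we call it the {\em reduction} of $\Lambda$ to $A_p$. Reductions compose.

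For each $m$ and all large $n$, Lemma \ref{boundary} gives a framework for the proper minor $M_n[m,m+1]$ that realises a pattern on $A_m$. Passing to a subsequence again, we may assume that this is a fixed pattern $\Gamma_m$ for all large $n$. By K\"onig's lemma, there are patterns $\Lambda_p$ on $A_p$ $(p\geq1)$ such that $\Lambda_{p+1}$ reduces to $\Lambda_p$, and each $\Lambda_p$ is the reduction of some $\Gamma_m$ with $m\geq p$.

The number of terminals of $\Lambda_p$ is non-decreasing in $p$. Discarding finitely many terms, we may assume that it is constant, and we identify the terminals of all the $\Lambda_p$. For a terminal $v$ and $p\leq q$, let $T^{p,q}_v$ be the tree of $\Lambda_q$ that shrinks to $v$ in $\Lambda_p$. It contains no other terminal. Paths of $\Lambda_p$ lift to paths of $\Lambda_q$, so we may also assume that the components of $\Lambda_p$ induce the same partition of the terminals for all $p$.

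Fix a terminal $v$, and put $F^q=E(\Lambda_q-v)$. A link $g$ at $v$ in $\Lambda_1$ has exactly one end in $T_v^{1,q}$. Let $g^q$ be the last edge of the path of $\Lambda_q$ that starts with $g$ and runs through $T_v^{1,q}$ to $v$. It is a link at $v$. Call the sequences $(F^q)_{q\geq1}$ and $(F^q+g^q)_{q\geq1}$ {\em test sequences}. There are finitely many test sequences, over all $v$ and $g$.

\begin{claim}\label{transfer}
There is an index $p$ such that, for every test sequence $(Y^q)$, every $q\geq p$, every $N$ that fits $A_q$, and every $B_0\subseteq E(N)-A_q$, we have $\sqcap_N(Y^q,B_0)=\sqcap_{N[p,q]}(Y^p,B_0)$.
\end{claim}
\begin{proof}[Subproof.]
Let $p\leq q$ be arbitrary, and put $C=C_{p,q}$ and $B=E(N)-A_q$. Since $C$ is skew to $B$, we have $\sqcap_{N[p,q]}(Y^p,B_0)=\sqcap_N(Y^p\cup C,B_0)$. The edges of $Y^p\cup C$ incident with $T_v^{p,q}$ are the edges of this tree and possibly $g^p$. Repeatedly remove from $Y^p\cup C$ an edge of the tree that is pendant at a vertex other than $v$. By (QG3) at that vertex, the edge is a coloop of the union of the current set with $B$. In the end no edge at $v$ remains, except for $g^q$ when $g^p\in Y^p$. So we reach a set $Y\subseteq Y^q$ with
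\[\sqcap_N(Y,B_0)=\sqcap_{N[p,q]}(Y^p,B_0)\quad\text{for all }B_0\subseteq B.\]

The number $\pi_q=\sqcap_N(Y^q,B)=r(Y^q)+r^*(A_q)-r^*(A_q-Y^q)-|Y^q|$ does not depend on $N$. Taking $B_0=B$ gives $\pi_p=\sqcap_N(Y,B)\leq\pi_q\leq k$. Choose $p$ so large that $\pi_q=\pi_p$ for all $q\geq p$ and all test sequences. The function $r_N(Y^q\cup B_0)-r_N(Y\cup B_0)$ is non-increasing in $B_0$, and it now has the same value at $\emptyset$ and at $B$. So it is constant, and $\sqcap_N(Y^q,B_0)=\sqcap_N(Y,B_0)$.
\end{proof}

Take this $p$, and take $m\geq p$ such that $\Gamma_m$ reduces to $\Lambda_p$. Put $q=m+1$, let $M=M_n$ for a large $n$, and put $B=E(M)-A_q$. Reducing the realisation of $\Gamma_m$, we obtain a connected framework $G$ for $M[p,q]$ that realises $\Lambda_p$. Form $G^*$ from $G$ by replacing $\Lambda_p$ with $\Lambda_q$, keeping the terminals. Then $G^*$ has $r(M)$ vertices. For each vertex $v$ put $K_v=E(M)-\cl_M(E(G^*-v))$. This is a system, and $K_v$ contains all links at $v$ unless $v$ is a terminal.

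Let $v$ be a terminal, and put $B_0=B-\st(v)$, so that $K_v=E(M)-\cl_M(F^q\cup B_0)$. For $b\in B$, we have $b\notin K_v$ if and only if
\[\sqcap_M(F^q,B_0+b)-\sqcap_M(F^q,B_0)=r_M(B_0+b)-r_M(B_0).\]
Also $g^q\notin\cl_M(F^q)$, because $\Lambda_q$ has a realisation. So $g^q\notin K_v$ if and only if
\[\sqcap_M(F^q+g^q,B_0)=\sqcap_M(F^q,B_0)+1.\]
The corresponding equations in $M[p,q]$ decide whether $b$ and $g^p$ are in the closure of $E(G-v)$. By \ref{transfer} and (QG3) for $G$, the cocycle $K_v$ therefore contains every link at $v$ in $B$, and every edge $g^q$.

Two terminals in one component of $\Lambda_p$ are joined by a path in $\Lambda_1$. The lift of this path to $\Lambda_q$, extended to each terminal whose tree it visits, meets the terminals only in edges of the form $g^q$. So the two terminals are joined in the graph of the system. Since $G$ is connected, one component $H$ of that graph contains all terminals and all vertices outside $\Lambda_q$. Any other component consists of non-terminal vertices of $\Lambda_q$. Some link of $\Lambda_q$ leaves it, and this link is a half-edge of the system. By Lemma \ref{basic} (4), $A_q$ contains a lifting set of $M$. This contradicts our choice of the numbered elements.
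\end{proof}

\section{Frameworks with a large wall}

A {\em wall of radius $t\geq1$} is a subdivision of the part of the hexagonal lattice formed by the hexagons within distance $t$ of a fixed hexagon. A smaller such patch inside it gives a {\em subwall}. The {\em perimeter} of a wall is its outer cycle, and its other vertices are {\em interior}. For a subwall $W$ of $\Omega$, let $\Omega\ominus W$ be obtained by deleting the interior vertices of $W$. Two parts of a wall are {\em far apart} if at least ten hexagons lie between them.

A wall is a subdivision of a simple $3$-connected graph. It remains one after deleting the interiors of subwalls that are far from each other and from the perimeter. In such a subdivision, the paths replacing the edges are the {\em segments}.

If $G$ is a connected framework for $N$, then
\[\lambda_{M(G)}(X)-1\leq\lambda_N(X)\leq|V(X)\cap V(E(G)-X)|+1.\]
Graphs of large branch-width contain large walls \cite{RS5,RS10}, and cycle matroids of large walls have large branch-width \cite{HM}. So $N$ has large branch-width if and only if $G$ contains a large wall.

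Recall that, in a connected loopless graph, a cocircuit whose deletion leaves a connected matroid is a star.

\begin{lemma}\label{three}
If a wall with three disjoint unbalanced cycles is a framework for $N$, then $N$ is connected and non-graphic.
\end{lemma}
\begin{proof}
A matroid is connected if it has a $2$-connected framework with two disjoint unbalanced cycles. Indeed, the two cycles lie in a common circuit, and (F4) applies along an ear decomposition starting at one of them. So $N$ is connected.

Contract all but one edge of each segment. We obtain a minor $N'$ with a $3$-connected framework on $r(N')$ vertices. Deleting any vertex leaves two disjoint unbalanced cycles, so each star is a cocircuit whose deletion leaves a connected matroid. If $N'$ were the cycle matroid of a connected graph, these $r(N')$ sets would be stars of that graph. They cover each edge twice, so its remaining vertex would be isolated, a contradiction.
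\end{proof}

Suppose that a loopless matroid $N$ has a restriction $M(Y)$, where $Y$ is a subdivision of a simple $3$-connected graph. An element $g\in\cl(Y)-Y$ {\em splits} a segment if that segment is not contained in a series class of $N|(Y+g)$. In any graph representing $N|(Y+g)$, the segments are paths by Whitney's $2$-isomorphism theorem, and $g$ splits exactly those that have an end of $g$ in their interior.

\begin{lemma}\label{glue}
In this situation, let $g,h\in\cl(Y)-Y$ be distinct. Suppose that $N\del g$ and $N\del h$ are graphic and that $N\del g,h$ is connected. If no segment is split by both $g$ and $h$, then $N$ is graphic.
\end{lemma}
\begin{proof}
Put $O=N\del g,h$. Every $2$-separation of $M(Y)$ has a side inside a segment. So the decomposition of $O$ by $2$-sums (\cite{Oxley}, Theorem 8.3.10) has a node $M(H)$, with $H$ a $3$-connected graph, such that the set $O_\varepsilon$ of elements replacing an edge $\varepsilon$ of $H$ always meets $Y$ inside one segment. Every connected graph for $O$ is obtained from $H$ by replacing each $\varepsilon$ with a two-terminal graph on $O_\varepsilon$, and these two-terminal graphs can be chosen independently.

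Take a graph for $N\del h$ and a graph for $N\del g$. If an end of $g$ is an inner vertex of $O_\varepsilon$ in the first graph, then $g$ splits the segment that meets $O_\varepsilon$. The same holds for $h$ in the second graph. So no $O_\varepsilon$ has inner ends of both. Take $O_\varepsilon$ from the first graph if it has an inner end of $g$, and from the second graph otherwise. This gives a graph $\Gamma$ with $M(\Gamma\del h)=N\del h$ and $M(\Gamma\del g)=N\del g$.

For each vertex $v$, the set $E(O)-\st_\Gamma(v)$ is a hyperplane of $O$. Its closure in $N$ contains $g$ exactly when $g\notin\st_\Gamma(v)$, and likewise for $h$. So every star of $\Gamma$ is a cocircuit of $N$, and $N=M(\Gamma)$ by Theorem \ref{ggw}.
\end{proof}

\begin{lemma}\label{core}
For every $t$ there is an integer $w$ with the following property. Let $G$ be a connected framework for a connected non-graphic matroid $N$ with branch-width at least $w$. Then there are a wall $\Omega$ in $G$, a subwall $\Omega'$ of radius $t$, and a set $Z\subseteq E(N)$ such that
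\begin{enumerate}
\item $N|Z$ is connected and non-graphic, and $Z$ contains an edge of $\Omega$,
\item $\Omega'$ is a framework for a minor of $N/Z$, and
\item if $G[Z]$ is connected, then it is disjoint from $\Omega'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a very large wall in $G$, and two disjoint large subwalls of it. If the first has three disjoint unbalanced cycles, then by Lemma \ref{three} we can take $Z$ to be its edge set and $\Omega'$ inside the second. We may therefore assume that $G$ contains a balanced wall $\Omega$ whose radius is large in terms of $t$.

Let $N_0=N/C\del D$ be a connected non-graphic minor that has at most eleven elements and contains an edge of $\Omega$. Let $C'$ be a basis of $(N/\Omega)|(C-\Omega)$. Let $N_1$ be the component of $(N|(\Omega\cup C\cup E(N_0)))/C'$ that contains $\Omega$. Then $N_1|\Omega=M(\Omega)$, and $N_1$ has $N_0$ as a minor. Call the elements of $N_1$ outside $\Omega\cup E(N_0)$ {\em chords}. They are spanned by $\Omega$, so deleting chords keeps $N_1$ connected. After deleting some, we may assume that $N_1$ is non-graphic but $N_1\del g$ is graphic for every chord $g$.

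\begin{claim}\label{chords}
There are segments $\sigma_1,\sigma_2$ of $\Omega$ such that all but at most twenty chords are spanned by $\sigma_1$ or by $\sigma_2$.
\end{claim}
\begin{proof}[Subproof.]
We may assume that there are more than twenty chords. Set one aside, and view the others in a graph for its deletion. By Lemma \ref{glue}, any two chords split a common segment. So there are two segments $\sigma_1,\sigma_2$ such that every chord splits one of them. It suffices to show that, for a segment $\sigma$, at most six chords have one end in the interior of $\sigma$ and the other end outside $\sigma$.

Suppose that $g_1,\ldots,g_7$ are such chords, in order along $\sigma$, with ties allowed. Each $\Omega+g_i$ is a subdivision of a simple $3$-connected graph. For $j\geq3$, Lemma \ref{glue} shows that $g_1$ and $g_j$ split a common segment of $\Omega+g_2$, and this segment is not part of $\sigma$. So the other ends of $g_3,\ldots,g_7$ lie in the interior of a single segment $\sigma'$ of $\Omega$. Three of these five chords, say $g,g',g''$, occur in monotone order along both $\sigma$ and $\sigma'$. Then $g$ and $g''$ split no common segment of $\Omega+g'$, contrary to Lemma \ref{glue}.
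\end{proof}

Theorem \ref{ggw} (2) turns $G$ into a framework $G_1$ for $N_1$. Since $r_{N_1}(\Omega)=|V(\Omega)|-1$, at most one vertex of $\Omega$ is lost in this process, by removal or by identification. Each element belongs to at most two of the cocycles $E(N_1)-\cl(E(G_1-v))$. Hence, by \ref{chords}, $\st_\Omega(v)$ is a cocycle of $N_1$ for every vertex $v$ outside a bounded number of segments. Choose a subwall of radius $t+2$, far from the perimeter, all of whose vertices have this property. Let $U$ be its set of interior vertices. Let $W$ and $\Omega'$ be the concentric subwalls of radii $t+1$ and $t$, and let $U'$ be the set of interior vertices of $W$. Put
\[N_2=N_1\del\st_\Omega(U'),\qquad N_3=N_1\del\st_\Omega(U).\]

By (\ref{drop}), these deletions lower the rank by at least $|U'|$ and $|U|$, respectively. They lower the rank of $M(\Omega)$ by exactly these amounts, so equality holds. It follows that a separator of $N_2$ or $N_3$ disjoint from $\Omega$ is a separator of $N_1$. Hence $N_2$ and $N_3$ are connected.

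\begin{claim}
$N_2$ is non-graphic.
\end{claim}
\begin{proof}[Subproof.]
Let $X$ be the set of edges of $\Omega$ with both ends in $U$, and put $K=\st_\Omega(U)-X$. By the rank equalities, $\st_\Omega(U')$ becomes a separator when the perimeter of $W$ is contracted in $N_1$. So $N_1/X$ is a minor of $N_2$. Similarly, $K$ is a cocircuit of $N_1/X$, and $N_1/X\del K=N_3$. If $N_2$ is graphic, then $K$ is therefore the star of a vertex in a connected graph for $N_1/X$. Replace this vertex by the subgraph $\Omega[X]$, attaching $K$ as in $\Omega$. The result is a connected graph on $r(N_1)+1$ vertices whose stars are cocycles of $N_1$. So $N_1$ is graphic, a contradiction.
\end{proof}

Let $Z$ be the component of $N|(E(N_2)\cup C')$ containing $E(N_2)$. Then (1) holds. The matroid $N_1/E(N_2)$ is a minor of $N/Z$, and by the rank equalities it is the cycle matroid of $W$ with its perimeter contracted. This gives (2). It also shows that a minimal path in $W$ from a vertex of $\Omega'$ to the perimeter of $W$ is independent in $N/Z$. If $G[Z]$ is connected, then it is unbalanced, so every path with both ends in $V(Z)$ and no edge in $Z$ is dependent in $N/Z$. This gives (3).
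\end{proof}

\section{Proof of Theorem \ref{main}}

We begin with two lemmas that compare representations. Let $J$ and $J'$ be frame representations of a connected matroid $Q$, both balanced if $Q$ is graphic. A non-empty set $A$ is {\em tight} if $Q|A$ is connected, and is non-graphic in the case that $Q$ is non-graphic. For a tight set $A$, the graphs $J[A]$ and $J'[A]$ are connected. Both have $r(A)+1$ vertices if $Q$ is graphic, and $r(A)$ vertices otherwise. The union of two intersecting tight sets is tight, and the additions in (F4) preserve tightness.

\begin{lemma}\label{ear}
Let $A'$ and $A''$ be intersecting tight sets, and let $Y$ be a $2$-connected subgraph of $J-V_J(A'\cup A'')$. Suppose that $J$ has two disjoint paths from $Y$ to $V_J(A'\cup A'')$ that meet this set only in their ends, one end being outside $V_J(A'')$ and the other outside $V_J(A')$. Put $S=V_{J'}(A')\cap V_{J'}(A'')$.
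\begin{enumerate}
\item Every edge of $Y$ is a link of $J'$ with no end in $S$.
\item If $Y$ is unbalanced, then every loop $g$ of $J$ at a vertex of $Y$ is a loop of $J'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $a'\in V_J(A')$ and $a''\in V_J(A'')$ be the two ends. Every edge of $Y$ lies on a path $P$ from $a'$ to $a''$ with no other vertex in $V_J(A'\cup A'')$. The set $A'\cup A''\cup P$ is tight. So, in $J'$, the set $P$ has $|P|-1$ vertices outside $V_{J'}(A'\cup A'')$, and each of them is incident with at least two edges of $P$. Since $r(A'\cup P)=r(A')+|P|$, the set $P$ also has a vertex in $V_{J'}(A'')-V_{J'}(A')$. By symmetry it has one in $V_{J'}(A')-V_{J'}(A'')$. This accounts for $2|P|$ incident vertex-edge pairs, which proves (1).

For (2), choose $P$ through the vertex of $g$, and divide it there into paths $P'$ and $P''$ containing $a'$ and $a''$. The sets $A'\cup P'+g$ and $A''\cup P''+g$ are tight, and so is their union. They have $|S|+1$ common vertices in $J$, and hence in $J'$. So if $g$ is a link of $J'$, it has an end in $S$. But $g$ lies in a circuit within $Y+g$, and by (1) that end would have degree one in this circuit.
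\end{proof}

\begin{lemma}\label{trace}
Let $G$ be a strong framework for a connected matroid $N$. Let $Z$ be a non-empty set such that every component of $N|Z$ is non-graphic, and let $Q$ be a component of $N/Z$ of positive rank. Then $Q$ has a connected frame representation $J$, balanced if $Q$ is graphic, in which each vertex $y$ is of one of two kinds.
\begin{enumerate}
\item {\em Ordinary:} $y\in V(G)-V_G(Z)$, and $\st_J(y)=\st_G(y)$ is a cocircuit of $N$.
\item {\em Special:} there is a set $Z_y$, equal to $Z$ or to a component of $G[Z]$, such that the elements of $Q$ incident in $G$ with $V_G(Z_y)$ form a non-empty subset of $\st_J(y)$.
\end{enumerate}
Special vertices occur only when $Q$ is graphic. The sets $Z_y$ are pairwise disjoint unions of series classes of $N|Z$.
\end{lemma}
\begin{proof}
Suppose that $G[Z]$ contains a cycle in $\cL$. By (F3) we can take $J$ to be the block of $G/Z$ with edge set $E(Q)$. Its special vertices are the contracted components of $G[Z]$ that lie in it. Suppose that a series pair $\{a,b\}$ of $N|Z$ meets two components of $G[Z]$. By (\ref{rank}), $G[Z]$ has just these two components, and its unbalanced cycles are those that use $a$ or $b$. Exchanging an end of $a$ with an end of $b$ then gives a graph with cycle matroid $N|Z$, a contradiction.

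Otherwise $G$ is connected by (F2). Its stars are cocircuits, so by (F3) the set $E(Q)$ forms a component $J^-$ of $G\circ Z$. Some edge of $J^-$ is incident in $G$ with $V_G(Z)$, and $J^-$ has $r(Q)$ vertices. If $Q$ is non-graphic, take $J=J^-$. If $Q$ is graphic, obtain $J$ by turning all loops of $J^-$ into links to one new vertex $y$, and put $Z_y=Z$. The stars of the ordinary vertices are $r(Q)$ cocircuits of the binary matroid $Q$. They are linearly independent over $GF(2)$, since $J$ is connected. So they span the cocircuit space of $Q$, and $Q=M(J)$.
\end{proof}

The next lemma is the main step. We contract a piece of a wall, take a framework for the resulting minor, and split one of its vertices.

\begin{lemma}\label{wide}
There is an integer $w$ with the following property. Let $M$ be an excluded minor. Let $Z$ be a non-empty set such that $M|Z$ has corank at most ten and has only non-graphic components. If a component $Q$ of $M/Z$ is a frame matroid, then $Q$ has branch-width at most $w$.
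\end{lemma}
\begin{proof}
Suppose that the branch-width of $Q$ is very large, and put $B=E(Q)$. A component of $M|Z$ with corank $c$ has a connected framework with $c$ more edges than vertices and with minimum degree at least two. This is a subdivision of a graph with at most $3c$ edges. So $M|Z$ has at most $30$ series classes. Put $n=9\cdot2^{30}+32$.

If $Q$ is graphic, let $J$ be a $2$-connected graph with $Q=M(J)$, let $\Omega=\Omega'$ be a large wall in $J$, and put $A=\emptyset$. Otherwise let $J$ be a connected frame representation of $Q$. Lemma \ref{core} then gives a wall $\Omega$, a large subwall $\Omega'$, and a tight set $A$ that contains an edge of $\Omega$ and has no vertex in $\Omega'$.

In both cases choose subwalls $\Omega_0,\ldots,\Omega_n$ of $\Omega'$ of radius one, far from each other and from the perimeter of $\Omega'$. Arrange that a further subwall $\Omega^*$ contains $\Omega_1$ and $\Omega_2$ far from its own perimeter, and is far from the other $\Omega_i$ and from the perimeter of $\Omega'$. For each $i$ we define the following.
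\begin{itemize}
\item $f_i=u_iv_i$ is an edge of the central hexagon of $\Omega_i$.
\item $R_i$ is the block of $J-\{u_i,v_i\}$ containing $\Omega\ominus\Omega_i$, and $A_i=A\cup R_i$.
\item $P_i$ is the block of $J-V(A_i)$ containing $f_i$, and $T_i$ is a spanning tree of $P_i$.
\item $x_i$ is the vertex of $J/T_i$ that results from $T_i$, and $Q_i$ is $Q/T_i$ with its matroid loops deleted.
\end{itemize}
By (F4), $A_i$ is tight. For $j\neq i$, the $2$-connected graph $P_j$ avoids $u_i$ and $v_i$ and shares $f_j$ with $R_i$, so $P_j\subseteq R_i$. In particular the $P_i$ are pairwise disjoint. The tree $T_i$ is independent in $Q/A_i$. So, in $M$, it is skew to $Z\cup A_i$, and it is also skew to $E(M)-B$.

An edge $g\in P_i-T_i$ is {\em residual} if the cycle in $T_i+g$ is not a circuit of $M$. Let $N_i$ be obtained from $M/T_i$ by deleting the non-residual edges of $P_i-T_i$, which are loops.

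\begin{claim}\label{conn}
$Q_i$ is connected. If each residual edge of $P_i$ belongs to $Q_i$ or to a circuit of $N_i$ that meets $Q_i$, then $N_i$ is connected.
\end{claim}
\begin{proof}[Subproof.]
Let $X$ be the component of $Q_i$ containing $A_i$. If $X$ does not span $Q_i$, then $(J/T_i)-V(X)$ has a component $U$. By (F4), $U$ and its incident edges form a balanced subgraph attached at a single vertex. The wall gives two disjoint paths from $P_i$ to $R_i$, so $x_i\notin V(U)$. Since $P_i$ is a block of $J-V(A_i)$, this subgraph is attached at a single vertex in $J$ too. By (F1), this contradicts the connectivity of $Q$. So $Q_i$ is connected.

Under the stated hypothesis, a separator of $N_i$ that avoids $Q_i$ avoids $B$. It is then skew to $T_i$, so it is a separator of $M$, and hence is empty.
\end{proof}

Whenever $i\geq1$ and $N_i$ is connected, fix a strong framework $G_i$ for $N_i$, and let $J_i$ be the representation of $Q_i$ given by Lemma \ref{trace}. For a vertex $z$ of $G_i$, put $K_z=\st_{G_i}(z)$ if $z$ is incident with a link, and $K_z=\emptyset$ otherwise. These sets are cocycles of $M$.

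\begin{claim}\label{split}
If $i\geq1$ and $N_i$ is connected, then $J_i$ has a vertex $y_i\notin V_{J_i}(A_i)$ whose star contains $E(P_i)\cap E(Q_i)$, and which satisfies the following. Either $y_i$ is special, or some residual edge of $P_i$ belongs to $K_z$ for a vertex $z\neq y_i$.
\end{claim}
\begin{proof}[Subproof.]
The graph $J^\circ=J\circ A_i$ is a frame representation of $Q/A_i$, apart from loops, and has $r(Q/A_i)$ vertices. By tightness, $J_i$ has exactly $r(Q/A_i)-|T_i|$ vertices $y$ outside $V_{J_i}(A_i)$. The star of each is a cocircuit of $Q/A_i$ that avoids $T_i$. Deleting it from $J^\circ$ leaves exactly one balanced component, with vertex set $S^y$ say, and all its edges are incident with $S^y$. The set $S^y$ contains $V(P_i)$ or is disjoint from it.

Suppose that every $S^y$ is disjoint from $V(P_i)$. Add to $J^\circ$ an unbalanced loop $h$ at a vertex of $P_i$. The stars remain cocircuits, so by (\ref{drop}) the complement of their union has rank at most $|T_i|$. But it contains the independent set $T_i+h$. Hence $V(P_i)\subseteq S^y$ for some $y$, which we take as $y_i$. Put $K=\st_{J_i}(y_i)$. An edge of $P_i$ that is in $Q_i$ forms an unbalanced cycle with $T_i$, so it is in $K$.

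Suppose that neither alternative holds. As $P_i$ is a block of $J^\circ$, its vertices lie in distinct components of $J^\circ\del E(P_i)$. For $v\in V(P_i)$, let $S_v$ be the part of $S^{y_i}$ in the component containing $v$. These sets partition $S^{y_i}$. Put
\[K'_v=\st_{P_i}(v)\cup\big((K-E(P_i))\cap\st_{J^\circ}(S_v)\big).\]
Then $S_v$ is the vertex set of a balanced component of $J^\circ\del K'_v$. Each edge of $K'_v$ leaves this component or makes it unbalanced. So $K'_v$ is a cocycle of $Q/A_i$, and hence of $M$.

In the family $(K_z)$, replace $K_{y_i}=K$ by the sets $K'_v$. This gives a system in $M$, whose graph is obtained by expanding the vertex $y_i$ of $G_i$ to $P_i$. If $G_i$ is disconnected, choose one vertex in each component and replace their cocycles by their union. By (F2), we now have a system of $r(N_i)+|T_i|=r(M)$ cocycles with a connected graph, contrary to Lemma \ref{basic} (1).
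\end{proof}

\begin{claim}\label{probe}
Let $W$ be one of $\Omega_1,\ldots,\Omega_n,\Omega^*$, and suppose that $\Omega_i\not\subseteq W$. Let $Y$ be the union of $W$ and those $P_j$ with $\Omega_j\subseteq W$. Then there are tight sets $A'$ and $A''$ that satisfy the hypotheses of Lemma \ref{ear} for $Y$ in $J[A_i]$, and that both contain every $P_k$ with $k\neq i$ and $\Omega_k\not\subseteq W$.
\end{claim}
\begin{proof}[Subproof.]
Let $W^+$ be the subwall concentric with $W$ whose radius is larger by one. Take two segments that join the perimeters of $W$ and $W^+$. Their outer ends lie in the interiors of two distinct segments of $\Omega\ominus W^+\ominus\Omega_i$. Delete one or the other of these latter two segments from that graph, and add $A$ and the stated $P_k$. The two resulting sets are as required.
\end{proof}

We use the index $0$ to learn which cycles are circuits of $M$. Let $N$ be a connected one of $M\del f_0$ and $M/f_0$. Then $N|(Z\cup A_0)=M|(Z\cup A_0)$. Let $G_0$ be a strong framework for $N$, and let $J_0$ be given by Lemma \ref{trace} for the component of $N/Z$ containing $A_0$.

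\begin{claim}
$Q$ is graphic.
\end{claim}
\begin{proof}[Subproof.]
Suppose not, and put $Y=\Omega^*\cup P_1\cup P_2$. By \ref{probe} and Lemma \ref{ear} (1), all edges of $Y$ are links of $J_0$. There are no special vertices, so $G_0[Y]$ is disjoint from $G_0[Z]$. Since $N/Z$ is non-graphic, $G_0[Z]$ has no cycle in $\cL$. Hence $Y$ is skew to $Z$, and $M|Y=Q|Y$. So the residual edges of $P_1$ and $P_2$ are those that close unbalanced cycles of $J$. By \ref{conn}, $N_1$ and $N_2$ are connected. By \ref{split}, both $P_1$ and $P_2$ have residual edges, so both are unbalanced.

Let $Y'$ be the block of $Y/T_1$ containing $P_2$. It is unbalanced, and it contains $x_1$ and the perimeter of $\Omega^*$. Apply Lemma \ref{ear} to $Q_1$ and $Y'$, with the representations given by $J/T_1$ and $J_1$, and with the same $A'$ and $A''$ as before. Every edge of $Y'$ is a link of $J_1$, so it has no end in $V_{G_1}(Z)$. Every residual edge $g$ of $P_1$ is a loop of $J_1$, and this loop is at $y_1$ by \ref{split}. Since $M|Y=Q|Y$, some circuit of $N_1$ within $Y'+g$ contains $g$. By (QG3), $g$ has no end in $V_{G_1}(Z)$ either. So $g$ is a loop of $G_1$ at $y_1$, contrary to \ref{split}.
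\end{proof}

Thus $A=\emptyset$ and $A_i=R_i$. By \ref{probe} and Lemma \ref{ear} (1), for distinct $j,k\geq1$ other than $i$, the subgraphs $J_i[P_j]$ and $J_i[P_k]$ are disjoint whenever $J_i$ is defined.

\begin{claim}\label{special}
For all but at most $32$ indices $i\geq1$, the matroid $N_i$ is connected and $y_i$ is special.
\end{claim}
\begin{proof}[Subproof.]
The graph $J_0$ has at most $30$ special vertices. Discard each $i$ for which $J_0[P_i]$ contains one. For a remaining index $i$, let $C$ be a cycle of $P_i$ that is not a circuit of $M$. Then $C$ is an unbalanced cycle of $G_0$ disjoint from $G_0[Z]$. It is dependent in $N/Z$, so it is in $\cL$. Two such cycles from different $P_i$ are disjoint in $G_0$, and so their union is a circuit of $M$.

If at most two of the remaining $P_i$ contain such a cycle, discard these too. Now let $g$ be a residual edge of a remaining $P_i$. There are such cycles $C_j\subseteq P_j$ and $C_k\subseteq P_k$ with $i,j,k$ distinct, and then $C_j+g$ and $C_k+g$ are circuits of $N_i$. So $N_i$ is connected by \ref{conn}. A cocycle $K_z$ containing $g$ would meet both $C_j$ and $C_k$. This is impossible, because $J_i[P_j]$ and $J_i[P_k]$ are disjoint. By \ref{split}, $y_i$ is special.
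\end{proof}

There are at most $2^{30}$ unions of series classes of $M|Z$. So there is a set $I$ of nine indices as in \ref{special} for which the sets $Z_{y_i}$ are all equal, say to $Z'$. Put $Z''=Z-Z'$. For $X\subseteq B$, define
\[\psi(X)=\sqcap_M(Z',Z''\cup X)=\psi(\emptyset)+r_{M/Z''}(X)-r_Q(X).\]
This function is non-decreasing. For $i\in I$, the subgraphs $G_i[Z']$ and $G_i[Z''\cup R_i]$ are disjoint, because $y_i\notin V_{J_i}(R_i)$. So $\psi(R_i)\leq1$ by (F1).

\begin{claim}\label{psi}
$\psi(B)=\psi(R_i)$ for some $i\in I$.
\end{claim}
\begin{proof}[Subproof.]
Delete the interiors of all $\Omega_i$ from $\Omega$, and take a spanning tree of what remains. Extend it to a spanning tree of $\Omega$, and then to a spanning tree $F$ of $J$. A fundamental cycle $C$ of $F$ meets at most two of the interiors. Take two disjoint minimal paths from $C$ to $\Omega$, possibly of length zero. If $C$ and these paths avoid the interior of $\Omega_i$, then their union with $\Omega\ominus\Omega_i$ is $2$-connected, so $C\subseteq R_i$. This fails for at most four indices. Hence any two fundamental cycles lie in a common $R_i$ with $i\in I$.

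Let $\rho$ be the rank function of $M/(Z''\cup F)$, so that $\psi(B)=\psi(\emptyset)+\rho(B-F)$. Choose $H\subseteq B-F$ with $|H|=\rho(H)=\min\{2,\rho(B-F)\}$. Let $X$ be the union of the fundamental cycles of the edges in $H$, and choose $i\in I$ with $X\subseteq R_i$. Then
\[\psi(\emptyset)+|H|\leq\psi(X)\leq\psi(R_i)\leq1.\]
So $|H|=\rho(B-F)$, and $\psi(B)\leq\psi(R_i)$.
\end{proof}

Take $i$ as in \ref{psi}. Then $Z'$ and $B-R_i$ are skew in $M/(Z''\cup R_i)$. Since $y_i$ is special, some vertex $z\in V_{G_i}(Z')$ is incident with an element of $Q_i$. The cocircuit $K_z$ of $M$ meets both $Z'$ and $B$, and avoids $Z''\cup R_i$. By skewness, $K_z\cap B$ is a cocycle of $M|(Z\cup B)$. It is therefore a cocycle of $Q$, and hence of $M$. But it is a non-empty proper subset of the cocircuit $K_z$. This contradiction proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}.]
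By Theorem \ref{narrow}, it suffices to bound the branch-width of an excluded minor $M$. Suppose that it is very large. By Lemma \ref{basic} (2), there is an element $e$ such that $M/e$ is connected and non-graphic. Lemma \ref{core}, applied to $M/e$, gives a set $X$ such that $M|(X+e)$ is non-graphic and $M/(X+e)$ has large branch-width. Let $Z_0\subseteq X+e$ be minimal such that $M|Z_0$ is non-graphic. Then $M|Z_0$ is connected and has corank at most five, and some component $Q_0$ of $M/Z_0$ has large branch-width. By Lemma \ref{wide}, $Q_0$ is non-graphic.

Apply Lemma \ref{core} to $Q_0$. We obtain a minimal non-graphic restriction $Q_0|Z_1$ such that $Q_0/Z_1$ has large branch-width. By (F3), $Q_0/Z_1$ is a frame matroid. Put $Z=Z_0\cup Z_1$. Then $M|Z$ has corank at most ten, and each of its components has $M|Z_0$ or $Q_0|Z_1$ as a minor. Some component of $Q_0/Z_1$ has large branch-width, and it is a component of $M/Z$. This contradicts Lemma \ref{wide}.
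\end{proof}

\section{Proof of Theorem \ref{second}}

A basis $X$ of a matroid is {\em free} if $X+e$ is a circuit for every $e\notin X$. Removing a free basis from the set of bases gives a matroid \cite{CW}. This operation, called {\em tightening}, is the inverse of relaxing a circuit-hyperplane.

Let $c\geq100$. Let $T$ be the quotient of the square grid on $\mathbb Z^2$ by the lattice generated by $(2c,2)$ and $(-2,2c)$. It has $4(c^2+1)$ vertices, and $(1,0)$ and $(0,1)$ both have order $2(c^2+1)$ in the quotient group. So its horizontal edges form two cycles, as do its vertical edges. Obtain $H$ from $T$ by deleting the four edges of the square with {\em corners}
\[s_1=(0,0),\quad t_1=(1,0),\quad s_2=(1,1),\quad t_2=(0,1).\]
Let $P$ and $Q$ be the sets of horizontal and vertical edges of $H$. Then $P$ consists of an $s_1t_1$-path and an $s_2t_2$-path, and $Q$ consists of an $s_1t_2$-path and an $s_2t_1$-path. Every edge of either set joins the two paths of the other. Let $R$ be the edge set of the two disjoint paths
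\[(1,1),(2,1),\ldots,(2c,1),(2c,2)\qquad\text{and}\qquad(0,1),(0,2),\ldots,(0,2c),(-1,2c),\]
which join $s_2$ to $s_1$ and $t_2$ to $t_1$. For $X\in\{P,Q,R\}$, obtain $G_X$ from $H$ by identifying the two ends of each path of $X$. Then $X$ forms two disjoint cycles in $G_X$. Moreover, $Q$ is a Hamiltonian cycle of $G_P$, and $P$ is a Hamiltonian cycle of $G_Q$.

We treat the two classes together. In $\mathbb R^{V(H)}$, put
\[p=\begin{cases}s_1-s_2-2t_1+2t_2&\text{in the frame case,}\\ s_1+s_2-t_1-t_2&\text{in the lifted-graphic case.}\end{cases}\]
Let $N$ be the matroid on $E(H)$ in which an edge $uv$ is represented by $u-v$ modulo $p$. Then $r(N)=|V(H)|-2$ and $|E(N)|=2r(N)$.

In the frame case, each of the spaces $\langle s_1-2t_1,s_2-2t_2\rangle$ and $\langle s_1+2t_2,s_2+2t_1\rangle$ meets the span of the edge vectors in $\langle p\rangle$. Factoring them out shows that $G_P$ and $G_Q$ are frame representations of $N$. In the lifted-graphic case, factoring out $s_1-t_1$ or $s_1-t_2$ in addition to $p$ gives $M(G_P)$ or $M(G_Q)$. So $G_P$ and $G_Q$ are lifted-graphic representations of $N$.

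In both cases, the two cycles of $P$ in $G_P$ are unbalanced and cover all vertices, and every other edge joins them. The same holds for $Q$ in $G_Q$. Hence $P$ and $Q$ are free bases in the frame case, and circuit-hyperplanes in the lifted-graphic case. Obtain $M$ by tightening both in the first case, and by relaxing both in the second. The matroid $M$ is connected. Its restriction to a planar subgrid of $H$ avoiding the corners is the cycle matroid of that grid, so its branch-width tends to infinity with $c$. The next two lemmas therefore prove Theorem \ref{second}. The argument for the first is that of Chen and Geelen \cite{CG}.

\begin{lemma}
Every proper minor of $M$ belongs to the class under consideration.
\end{lemma}
\begin{proof}
Let $N_P$ and $N_Q$ be obtained from $N$ by altering only $P$ and only $Q$, respectively. A theta subgraph of $G_P$ that contains the Hamiltonian cycle $Q$ has the form $Q+e$, and its other two cycles are unbalanced. So we can reverse the status of $Q$ as balanced or unbalanced and keep the theta property. The result represents $N_Q$. Thus $N_Q$ is in the class, and similarly so is $N_P$. For $e\in P$ we have $M\del e=N_Q\del e$ and $M/e=N_P/e$. The case $e\in Q$ is symmetric.
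\end{proof}

\begin{lemma}
$M$ does not belong to the class under consideration.
\end{lemma}
\begin{proof}
We first find the small cocircuits.

\begin{claim}\label{small}
A cocircuit $K$ of $M$ with at most four elements is the star in $H$ of a non-corner vertex, or the union of the stars of two corners. In particular $|K|=4$.
\end{claim}
\begin{proof}[Subproof.]
The rank functions of $M$ and $N$ differ only on $P$ and $Q$, so $K$ is a cocircuit of $N$. Hence $K=\{uv\in E(H):x_u\neq x_v\}$ for some vector $x$ orthogonal to $p$. At most eight edges of $T$ have ends with different values. In the dual grid they form a subgraph with no vertex of degree one, which lifts to the plane because $c$ is large. So $x$ is constant outside a set of at most four vertices. We may assume that the constant is zero. Let $S$ be the support of $x$.

If $S$ contains no corner, then at most four edges of $T$ leave $S$, so $|S|=1$. Otherwise $S$ contains at least two corners, since $x$ is orthogonal to $p$. Every path of length four in $H$ that starts in $S$ meets $K$. Two straight paths of length four start at each corner, and these eight paths are edge-disjoint. Each non-corner vertex starts a straight path of length four that is edge-disjoint from all eight. As $|K|\leq4$, the set $S$ consists of exactly two corners.
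\end{proof}

Suppose that $M$ has a representation $G$ of the relevant kind. We may take $G$ to be connected. It has at least $r(M)$ vertices and exactly $2r(M)$ edges, and each star contains a cocircuit. By \ref{small}, $G$ is loopless, it has $r(M)$ vertices, and each star is a four-element cocircuit. An edge of $H$ between two non-corner vertices lies in only two of the sets listed in \ref{small}. So the star of every non-corner vertex of $H$ is a star of $G$. The two remaining stars of $G$ pair up the corners. Hence $G=G_X$ for some $X\in\{P,Q,R\}$, and $G[X]$ consists of two disjoint cycles.

In the frame case each of $P$, $Q$, and $R$ is a circuit of $M$, but the circuits of a frame representation are connected. In the lifted-graphic case each of them is independent in $M$, but two cycles of a lifted-graphic representation always have a dependent union. In both cases we have a contradiction.
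\end{proof}

\end{document}
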